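\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\BZ}{\mathbb Z}\newcommand{\BQ}{\mathbb Q}\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}\newcommand{\BP}{\mathbb P}
\newcommand{\CA}{\mathcal A}\newcommand{\CH}{\mathcal H}\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}\newcommand{\CX}{\mathcal X}\newcommand{\CM}{\mathcal M}
\newcommand{\Sp}{\mathrm{Sp}}\DeclareMathOperator{\Spec}{Spec}

\title{Torsion of every order in the cohomology of smooth proper schemes over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite abelian group embeds in the integral cohomology of a variety over $\BQ$ with good reduction at all primes. In the first part, we construct a smooth proper scheme over $\BZ$ birational to the moduli space of $n$-pointed curves of genus two. In the second part, we produce torsion classes of large order on the Siegel threefold of level one, starting from a Saito--Kurokawa form, and transfer them to this scheme.
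\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A question of Grothendieck, reported by Mazur \cite[pp.~242--243]{Maz}, asks which schemes are smooth and proper over $\Spec\BZ$. Most of what is known is negative. By Fontaine \cite{Fo} and Abrashkin \cite{Ab}, the generic fiber of such a scheme has $h^{i,j}=0$ for $i\neq j$ and $i+j\leq 3$. Schr\"oer \cite{Schr} has excluded Enriques surfaces. Under the Hasse--Weil conjecture, Chenevier \cite{Ch} has excluded hypersurfaces of degree at least three in a wide range of dimensions. The standard examples are flag varieties, toric varieties, Hilbert schemes of points on rational surfaces, and projective bundles over these, cf.\ the survey \cite{BMP}.

These examples have torsion-free cohomology (for Hilbert schemes, see \cite{To}). The present paper asks whether good reduction everywhere restricts torsion. Over a field or over $\BZ_p$, the Godeaux--Serre construction gives torsion of any order. However, it needs a Bertini theorem, and none is available for smoothness over $\BZ$. We know of no example over $\BZ$ in the literature with non-zero torsion in its Betti cohomology. Our main result is that all torsion occurs.

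\begin{theorem}\label{main}
For every finite abelian group $A$, there is a smooth proper scheme $X$ over $\BZ$, with geometrically connected fibers, such that $A$ is isomorphic to a subgroup of $H^*(X(\BC),\BZ)$. One can choose $X$ with generic fiber of general type.
\end{theorem}

By smooth and proper base change, the $p$-part of $A$ then occurs in the $p$-adic \'etale cohomology of every geometric fiber of characteristic $\neq p$. The scheme $X$ is a product of the following schemes $X_n$.

\begin{theorem}\label{model}
Let $n\geq4$. The stack $\CX_n$ of Definition \ref{defX} is smooth and proper over $\BZ$, and has finite diagonalizable stabilizers. Its locus of objects without automorphisms is a dense open subscheme of a smooth proper $\BZ$-scheme $X_n$, whose generic fiber is birational to $M_{2,n}$.
\end{theorem}

\begin{theorem}\label{tors}
For every prime power $p^j$, there are arbitrarily large $n$ for which $H^*(X_n(\BC),\BZ)$ contains an element of order $p^j$.
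\end{theorem}

By \cite[Thm.~1.1]{Schw} and \cite[Thm.~1.1]{BM}, the variety $M_{2,n}$ is of general type for $n\geq15$. The introduction of \cite{BMP} asks for smooth projective $\BZ$-schemes of non-negative Kodaira dimension, and the $X_n$ have all these properties except possibly projectivity. We stress that we do not claim that $X_n$ is projective. We also give no explicit bound for $n$ in Theorem \ref{tors}.

Let us comment on the proofs. The stack $\overline{\CM}_{2,n}$ is smooth and proper over $\BZ$, but its stabilizers are wild in characteristics $2$, $3$ and $5$. We remove the wild stabilizers by admitting more singular curves. Bergh's destackification theorem \cite{Be} then applies over $\BZ$. The idea of exchanging subcurves with few special points for singularities is due to Smyth \cite{Sm}, in genus one; for a version over $\BZ$, see Lekili--Polishchuk \cite{LP}. The work closest to Theorem \ref{model} is that of Battistella \cite{Ba}, who constructs such compactifications in genus two over $\BZ[1/6]$. Non-reduced curves of genus two, governed by piecewise linear functions, appear in Battistella--Carocci \cite{BC}. Our stability condition is a different one, designed for characteristic two. The valuative criterion for it becomes an obstacle problem on a metric tree.

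The torsion does not come from automorphisms. We start from a cuspidal class in degree two on a Siegel threefold of level $p$, and multiply it by a polynomial that is invariant modulo $p^k$. This way of changing the weight goes back to Ash--Stevens \cite{AS}. In the new weight, a theorem of Petersen \cite{Pe} shows that the product does not lift to characteristic zero. Its Bockstein is the torsion class we want.

The paper has two parts. In Part 1, we define $\CX_n$ (\S\ref{s:mod}) and prove Theorem \ref{model} (\S\ref{s:proper}). In Part 2, we construct torsion classes for $\Sp_4(\BZ)$ (\S\ref{s:Siegel}) and deduce Theorems \ref{tors} and \ref{main} (\S\ref{s:transfer}). Section \ref{s:Siegel} is independent of Part 1.

\section{Notations}

Twisted curves are understood as in \cite[App.~A]{AOV}, with stack structure only at nodes. They form a smooth algebraic stack over $\BZ$. A node of a curve of genus zero divides the curve into two \emph{sides}. An \emph{end} is an irreducible component with exactly one node. A \emph{cubic} is a binary form of degree three. In Part 2, varieties are complex and cohomology is singular cohomology.

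\part{A model of $M_{2,n}$ over the integers}

\section{The moduli problem}\label{s:mod}

\subsection{Frames}
A \emph{frame} over a scheme $S$ is a twisted curve $\CT\to S$ of genus zero with a line bundle $L$ of degree $3$, such that on every geometric fiber:
\begin{itemize}
\item the stabilizers are trivial or $\mu_2$, and act faithfully on $L$;
\item $L$ has degree $\geq0$ on each component, and degree $\geq1$ on each side of each node.
\end{itemize}
The degrees on the two sides of a node are $(\frac32,\frac32)$ if the node is stacky, and $(1,2)$ otherwise. A fiber with a stacky node is therefore a chain. The conditions are open, and deformations of $L$ are unobstructed. Hence frames form a smooth algebraic stack over $\BZ$, in which the locus with $\CT$ smooth is dense and irreducible.

\begin{lemma}\label{H1}
On each fiber, $H^1(L)=H^1(L^2)=0$. The direct images of $L$ and $L^2$ on $S$ are vector bundles of ranks $4$ and $7$, compatible with base change.
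\end{lemma}

\begin{proof}
The bundle $L^2$ descends to the coarse curve, where it has non-negative degree on each component. The same holds for $L$ if no node is stacky. Otherwise, cut the chain at its stacky nodes. The direct image of $L$ on the coarse curve is a sum of line bundles on the pieces. On each of the two outer pieces, the degrees are non-negative and add up to $1$. Each inner piece is a $\BP^1$ carrying $\CO(-1)$.
\end{proof}

\subsection{The stack $\CX_n$}
Sections $h$ of $L$ and $f$ of $L^2$ define a double cover
\[
C=\{y^2+hy+f=0\}\longrightarrow\CT
\]
inside the total space of $L$. We allow $C$ to be non-reduced. A section $v$ of $L$ acts by the \emph{shift} $y\mapsto y+v$, which replaces $(h,f)$ by
\[
(h_v,f_v)=(h+2v,\ f+hv+v^2).
\]
A section $P_i$ of the smooth locus of $C\to S$ lies over a section $x_i$ of the smooth locus of $\CT$. We call the $x_i$ the \emph{marks}. They are allowed to coincide.

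\begin{definition}\label{defX}
The stack $\CX_n$ parametrizes tuples $(\CT,L,h,f,P_1,\dots,P_n)$ as above such that on every geometric fiber:
\begin{itemize}
\item[(a)] $f$ does not vanish at any stacky node;
\item[(b)] every component with exactly two nodes on which $L$ has degree $0$ contains a mark;
\item[(c)] no non-zero section of $L$ vanishes at all the marks.
\end{itemize}
Isomorphisms are isomorphisms of frames composed with shifts.
\end{definition}

Condition (a) is invariant under shifts, since sections of $L$ vanish at stacky nodes. Conditions (a) and (c) are open. So is (b), because a component violating it specializes to a chain of such components. By (c), every end contains a mark.

Let $\CX_n^\circ$ be the open substack where $C$ is smooth, the marks are distinct, and $h^2-4f$ is non-zero at each mark. Its generic fiber is a dense open substack of $\CM_{2,n}$.

\subsection{Local structure}

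\begin{proposition}\label{local}
The stack $\CX_n$ is smooth and of finite type over $\BZ$, and $\CX_n^\circ$ is dense in it. It is covered by open substacks $[\Spec A/D]$ with $D$ diagonalizable.
\end{proposition}

\begin{proof}
By Lemma \ref{H1}, the stack of double covers is the quotient of a vector bundle over the stack of frames by a vector group. The stack $\CX_n$ is open in the $n$-th fiber power of the smooth locus of the universal cover. This gives smoothness and density. Condition (b) bounds the number of components, so $\CX_n$ is of finite type.

Fix a geometric point $\xi$. Choose $J\subset\{1,\dots,n\}$ such that the $x_j$, $j\in J$, enumerate the distinct marks at $\xi$. By (c), there are four indices in $J$ at which evaluation gives an isomorphism $H^0(L)\simeq\bigoplus L_{x_i}$. Near $\xi$, a unique shift makes $y(P_i)=0$ for these indices. Hence a neighborhood of $\xi$ is quasi-affine over the stack of tuples $(\CT,L,x_1,\dots,x_n)$.

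Label each node by the set of marks and the degree of $L$ on each of its sides. By (b), distinct nodes of a fiber have distinct labels. Labels are locally constant on the singular locus, so we may assume that only the labels present at $\xi$ occur. We may also assume that the $x_j$, $j\in J$, are disjoint. The coarse curve with these marks is then semistable. We may assume that its stabilization lies in an affine open of $\overline M_{0,J}$ on which the boundary divisors have equations $s_e$.

The curve $\CT$ arises from the stabilization by inserting chains at nodes and marks, and twisting. We use the standard description of such expansions, cf.\ \cite{ACFW} and \cite[App.~A]{AOV}. Since the nodes are labeled, an expansion amounts to a line bundle with a section $t_\epsilon$ for each label $\epsilon$, together with identifications $s_e=\prod t_\epsilon^{r_\epsilon}$. The product runs over the labels above $e$, and $r_\epsilon\in\{1,2\}$ is the order of the stabilizer. The bundle $L$ is determined by the labels and by its fiber along one mark. So the tuples $(\CT,L,(x_j)_{j\in J})$ in question form an open substack of the quotient of an affine scheme by a diagonalizable group $D$.

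The remaining marks are points of the coarse universal curve, on which $\omega(2\sum_J x_j)\otimes L^4$ is relatively ample. Thus a neighborhood of $\xi$ is $[Y/D]$, where $Y$ is quasi-projective with a $D$-linearized ample line bundle. The affine non-vanishing loci of semi-invariant sections cover $Y$.
\end{proof}

In particular, the stabilizers of $\CX_n$ are diagonalizable, and its diagonal is separated.

\section{Properness}\label{s:proper}

Let $K$ be an algebraic closure of a complete discretely valued field, with value group $\BQ$, valuation ring $R$ and residue field $\kappa$. Fix a point of $\CX_n^\circ(K)$. It is given by binary forms $h,f$ of degrees $3,6$ and points $P_i$ over distinct $x_i\in\BP^1(K)$. A \emph{model} is an extension of this point to $\CX_n(R)$.

\begin{proposition}\label{val}
A model exists. It is unique up to an isomorphism inducing the identity over $K$.
\end{proposition}

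\subsection{The obstacle}
Let $\CH$ be the union of the geodesic lines joining the $x_i$ in the Berkovich projective line, with the $x_i$ themselves removed. This is a metric tree with $n$ infinite rays. Its rational (type two) points $z$ correspond to smooth $R$-models of $\BP^1_K$, and a direction at $z$ gives a $\kappa$-point of that model.

For a binary form $u$ of degree $d$, let $\nu_z(u)$ be its Gauss valuation. In $\mathrm{SL}_2(K)$-coordinates $X,Z$ in which a given line joins $0$ and $\infty$, with parameter $r$, it is
\[
\nu_r\Big(\sum a_jX^jZ^{d-j}\Big)=\min_j\big(\mathrm{val}(a_j)+(j-d/2)r\big).
\]
Piecewise linear functions are assumed to have finitely many break points, all rational, and rational values at rational points. For such a function $\varphi$ and a direction $e$, set
\[
d_e(\varphi)=(\text{slope of $\varphi$ in the direction $e$})+\tfrac32 .
\]
For a cubic $u\ne0$, the number $d_e(\nu(u))$ is the number of roots of $u$ in the direction $e$. Concavity along geodesics means that $d_e+d_{e'}\leq3$ for distinct directions at a point. Equivalently, the forward value of $d$ does not increase along a geodesic. For a cubic $v$, put
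\[
\rho_v=\min\big(\nu(h_v),\tfrac12\nu(f_v)\big),\qquad \rho=\sup\nolimits_v\rho_v .
\]
Similar best approximations by squares are used in the study of stable reduction in residue characteristic two, comp.\ \cite{LM}. The difference $u=w-v$ satisfies $u^2+h_vu+f_v-f_w=0$. Hence
\begin{equation}\label{int}
\text{if }\rho_v(z)\geq c,\text{ then }\quad \rho_w(z)\geq c\iff\nu_z(w-v)\geq c .
\end{equation}
At a rational point $z$, rescale $y$ so that $\rho_v(z)=0$ and reduce the equation. By \eqref{int}, we have $\rho_v(z)=\rho(z)$ if and only if the reduction is not a square $(y-\bar u)^2$. In that case it defines a reduced curve $C_z$, independent of $v$ up to shift.

\begin{lemma}\label{rho}
\begin{itemize}
\item[(i)] On each geodesic line in $\CH$, we have $\rho=\rho_v$ for some $v$. Hence $\rho$ is piecewise linear and concave along geodesics, and $d_e(\rho)\in\frac12\BZ_{\geq0}$.
\item[(ii)] At a rational point $z$, we have $d_e(\rho)\geq1$ if and only if $C_z$ is singular above $e$.
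\item[(iii)] At any point, those $d_e(\rho)$ that are $\geq1$ have sum at most $3$.
\item[(iv)] Far out on each ray, $d_e(\rho)=0$ in the outward direction.
\end{itemize}
\end{lemma}

\begin{proof}
(i) In coordinates adapted to the line, ask that $f_v$ involve only odd powers of $X$. These are four quadratic equations in the four coefficients of $v$. Their leading forms have no common non-trivial zero, because the top term of $v^2$ is an even power. So there is a solution $v$. At any rational point of the line, a square reduction would give $\bar f_v=\bar u^2$. This forces $\bar u=0$, and then $\bar h_v=\bar f_v=0$, which is impossible.

(ii) Suppose $\rho_v(z)=\rho(z)$. Then $d_e(\rho_v)\geq1$ means that $\bar h_v$ vanishes at $e$ and $\bar f_v$ vanishes there to order two. In other words, the point $y=0$ above $e$ is singular. For one implication, choose $v$ as in (i). For the other, shift the singular point to $y=0$ and use $\rho\geq\rho_v$.

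(iii) For at most two such directions, this is concavity. Singular points in three or four fibers can be shifted simultaneously to $y=0$. With four, we get $\bar h_v=\bar f_v=0$, a contradiction. With three, we get $\bar h_v=aq$ and $\bar f_v=bq^2$, where $q$ is a cubic with simple roots. Since $C_z$ is reduced, $a^2\ne4b$. Now $\rho\leq\frac12\nu(h^2-4f)$ everywhere, with equality at $z$. So $d_e(\rho)\leq1$ in each of the three directions.

(iv) This follows from the same inequality, since $h^2-4f$ does not vanish at $x_i$.
\end{proof}

\subsection{Admissible functions}
A piecewise linear function $\varphi\leq\rho$ on $\CH$ is \emph{admissible} if it equals $\rho$ outside a compact set, and if, at each point where $\varphi<\rho$, the $d_e(\varphi)$ are non-negative integers with sum at most $3$. We call $z$ a \emph{contact point} if $\varphi(z)=\rho(z)$. We write $d_e=d_e(\varphi)$, and define the \emph{skeleton}
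\[
\Sigma=\{z\in\CH\mid d_e\leq2\text{ for all directions $e$ at }z\}.
\]

\begin{lemma}\label{skel}
Let $\varphi$ be admissible.
\begin{itemize}
\item[(i)] The function $\varphi$ is concave along geodesics, and $d_e\in\frac12\BZ_{\geq0}$. At a non-contact point, all $d_e$ are $\geq1$, and the point lies in $\Sigma$.
\item[(ii)] The set $\Sigma$ is a non-empty compact subtree. A direction $e$ at a point of $\Sigma$ runs along $\Sigma$ if and only if $d_e\geq1$. The sum of $d_e$ over these directions is at most $3$.
\item[(iii)] Either $\Sigma$ is a segment (possibly a point), or it consists of three segments issuing from one point, with outward value $d_e=1$ along each.
\end{itemize}
\end{lemma}

\begin{proof}
At a contact point, $d_e\leq d_e(\rho)$. With Lemma \ref{rho}, this gives the first sentence of (i). Suppose $d_e=0$ at a non-contact point. Then $\rho-\varphi$ does not decrease along rays in the direction $e$, which contradicts admissibility. As every point has at least two directions, (i) follows.

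At any point, at most one direction has $d_e\geq\frac52$. Follow such directions. We never turn back, and by Lemma \ref{rho}(iv) we do not escape along a ray. So we arrive in $\Sigma$. The set $\Sigma$ is closed and bounded. Between two of its points, the forward and backward values of $d$ are at most $2$ by concavity, hence at least $1$. Every other direction there also has $d_e\leq2$, so $\Sigma$ is connected. The description of the directions along $\Sigma$ is now clear. The bound on their sum is Lemma \ref{rho}(iii) at contact points, and holds by definition elsewhere.

A branch point of $\Sigma$ thus has three directions along $\Sigma$, each with $d_e=1$. Concavity gives (iii).
\end{proof}

Let $z_i$ be the point of $\Sigma$ nearest to $x_i$. It is a contact point, and $d_e\leq\frac12$ in the direction of $x_i$. The endpoints of $\Sigma$ are among the $z_i$. The \emph{vertices} of $\varphi$ are the $z_i$, the branch point of $\Sigma$ if there is one, and the points at which $\varphi|_\Sigma$ is not linear.

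\subsection{Models and admissible functions}
We recall the dictionary between semistable models and trees. A compact subtree with a finite set of rational vertices, including its endpoints and branch points, is the dual graph of a semistable model of $\BP^1_K$. Let $\varphi$ be linear on its edges, with $d_e\in\frac12\BZ$. Put $\mu_2$ at the nodes where $d_e\notin\BZ$. On the resulting twisted curve, the conditions $\nu_z\geq\varphi(z)$ at the vertices define a line bundle $L$ extending $\CO(3)$. Near a node, in coordinates in which $e$ points towards $X=0$, it is generated by a constant times $(X/Z)^{d_e}Z^3$.

The degree of $L$ on the side $e$ of a node is $d_e$. Its degree on the component $z$ is $3-\sum d_e$, the sum running over the edges at $z$. Every frame over $R$ extending $(\BP^1_K,\CO(3))$ arises in this way, and is determined by the tree, the vertices and $\varphi$. For a model, the tree lies in $\CH$, by (c).

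\begin{proposition}\label{dict}
\begin{itemize}
\item[(i)] An admissible function, with its skeleton and its vertices, defines a frame over $R$. The given $K$-point extends to this frame, and the extension satisfies all conditions of Definition \ref{defX} except possibly (c).
\item[(ii)] Every model arises in this way. Two models arising from the same function are isomorphic by an isomorphism inducing the identity over $K$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We get a frame by Lemma \ref{skel}(ii). To extend $C$, we need a cubic $v$ with $\rho_v\geq\varphi$ on $\Sigma$. If $\Sigma$ is a segment, use Lemma \ref{rho}(i).

Otherwise, let $\Sigma_1,\Sigma_2,\Sigma_3$ be the three segments issuing from $z_0$. Choose $v_j$ with $\rho_{v_j}\geq\varphi$ on $\Sigma_j$, and a mark $a_j$ beyond the end of $\Sigma_j$. Use coordinates at $z_0$, and normalize $\varphi(z_0)=0$. By \eqref{int}, the cubics $u_j=v_j-v_1$ are integral at $z_0$. The $a_j$ have distinct reductions, so there is an integral cubic $u$ with $u(a_j)=u_j(a_j)$ for all $j$. Since $u-u_j$ vanishes at $a_j$, we have $\nu(u-u_j)\geq\varphi$ on $\Sigma_j$. By \eqref{int}, the cubic $v=v_1+u$ has the required property.

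The points $P_i$ extend because $C$ is finite over $\CT$. As $z_i$ is a contact point, the part of $C$ over the interior of that component is an open part of $C_{z_i}$. Leaving $\Sigma$ towards $x_i$, we have $\rho=\varphi$ and $d_e\leq\frac12$. So $P_i$ is a smooth point by Lemma \ref{rho}(ii).

An edge with $d_e=\frac32$ consists of contact points, so $\rho_v=\varphi$ along it. Since $d_e(\nu(h_v))$ is an integer, we must have $\nu(f_v)=2\varphi$ along it. This is (a). Condition (b) follows from the definition of the vertices.

(ii) A model gives a tree $\Sigma'$, a function $\varphi$ on it, and a cubic $v$ with $\rho_v\geq\varphi$ at the vertices. By concavity, $\rho_v\geq\varphi$ on all of $\Sigma'$. Let $z_i$ be the component containing $x_i$. As $P_i$ is a smooth point, the reduction at $z_i$ is not a square, and it has no singular point above $x_i$. Hence $\varphi(z_i)=\rho(z_i)$, and $d_e(\rho)\leq\frac12$ in the direction of $x_i$. The tree $\CH$ leaves $\Sigma'$ only in these directions. So we may extend $\varphi$ continuously by $\rho$ outside $\Sigma'$.

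On an edge with $d_e=\frac32$, condition (a) gives $\nu(f_v)=2\varphi$. At interior rational points of the edge, $f_v$ reduces to a non-zero multiple of $X^3Z^3$, so the reduced equation is not a square. The edge therefore consists of contact points. At a non-contact point, all directions run along $\Sigma'$ and have $d_e\in\{1,2\}$. Their sum is at most $3$, because $L$ has non-negative degree on each component. Thus $\varphi$ is admissible.

Its skeleton is $\Sigma'$ by concavity, and its vertices are those of $\Sigma'$ by (b). Finally, by \eqref{int}, two choices of $v$ differ by a section of $L$.
\end{proof}

\subsection{Condition (c)}
An \emph{exit} of a compact subtree $\Lambda\subset\CH$ is a direction at a point of $\Lambda$ that leaves $\Lambda$. There are always at least two exits. For admissible $\varphi$, put
\[
w_\varphi(\Lambda)=\sum_{e\text{ exit of }\Lambda}\big(\lfloor d_e\rfloor+1\big).
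\]
We call $\varphi$ \emph{tight} if $w_\varphi(\Lambda)\geq4$ for all $\Lambda$.

\begin{lemma}\label{test}
Suppose $w_\varphi(\Lambda)\leq3$. Then $\Lambda$ meets $\Sigma$. There is a cubic $u$, with all its roots among the marks and with a root beyond each exit, such that $\nu(u)-\varphi$ increases strictly in the direction of each exit and along the part of $\Sigma$ beyond it.
\end{lemma}

\begin{proof}
Every exit has $d_e<2$. If $\Lambda$ missed $\Sigma$, the exit towards $\Sigma$ would have $d_e\geq\frac52$. One arrives at a branch point of $\Sigma$ with forward value $2$. So, by concavity, the part of $\Sigma$ beyond an exit $e$ is empty or a segment. Choose a mark $a_e$ beyond $e$ whose ray contains this part. Give $u$ a root of multiplicity $\lfloor d_e\rfloor+1$ at $a_e$, and put any remaining roots at marks. Then $d(\nu(u))>d(\varphi)$ along the whole ray from $e$ to $a_e$.
\end{proof}

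\begin{proposition}\label{tight}
The data attached to an admissible function $\varphi$ satisfy (c) if and only if $\varphi$ is tight.
\end{proposition}

\begin{proof}
The sections of $L$ over $R$ are the cubics $u$ with $\nu(u)\geq\varphi$ on $\Sigma$. By Lemma \ref{H1}, condition (c) therefore says the following. For each cubic $u\neq0$, the minimum of $\nu(u)-\varphi$ on $\Sigma$ is attained at some $z_i$ at which $u$ has no root in the direction of $x_i$.

Suppose $w_\varphi(\Lambda)\leq3$, and take $u$ from Lemma \ref{test}. The minimum is attained only on $\Lambda$. If $z_i\in\Lambda$, there is an exit in the direction of $x_i$, hence a root. So (c) fails.

Conversely, suppose $u$ violates (c). Let $\Lambda$ be a connected component of the locus in $\Sigma$ where the minimum is attained. Beyond an exit $e$ along $\Sigma$, the cubic $u$ has more than $d_e$ roots. Any other exit points from some $z_i$ towards $x_i$; it has $d_e\leq\frac12$, and there is a root beyond it. Hence $w_\varphi(\Lambda)\leq3$.
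\end{proof}

\subsection{Proof of Proposition \ref{val}}
By Propositions \ref{dict} and \ref{tight}, we must show that there is exactly one tight admissible function.

\emph{Uniqueness.} Let $\varphi$ be tight and $\varphi'$ admissible. We claim that $\varphi\leq\varphi'$. If not, let $\Lambda$ be a component of the compact set on which $\varphi-\varphi'$ attains its positive maximum. On $\Lambda$ we have $\varphi'<\rho$. At each exit, $d_e(\varphi')$ is thus an integer greater than $d_e(\varphi)$. So $w_\varphi(\Lambda)\leq\sum_{\rm exits}d_e(\varphi')$.

Subdivide $\Lambda$ into $k$ vertices and $k-1$ edges on which $\varphi'$ is linear. The values $d_e(\varphi')$ add up to at most $3$ at each vertex. The two directions of each edge contribute exactly $3$. The sum over the exits is therefore at most $3k-3(k-1)=3$. This contradicts tightness.

\emph{Existence.} For a cubic $u\ne0$ whose roots are marks, put $g_u=\rho-\nu(u)$ and
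\[
\psi_u(z)=\nu_z(u)+\max_i\ \inf_{[z,x_i)}g_u .
\]
Far out on the $i$-th ray, $g_u$ is constant if $u(x_i)\neq0$, and decreases to $-\infty$ otherwise. Since $n\geq4$, some mark is not a root. It follows that $\psi_u$ is finite and piecewise linear, that $\psi_u\leq\rho$, and that $\psi_u=\rho$ outside a compact set. If $\psi_u(z)<\rho(z)$, all the infima are smaller than $g_u(z)$. They are then constant near $z$, and so is $\psi_u-\nu(u)$.

There are only finitely many functions $\psi_u$. Their minimum $\varphi$ is admissible. Indeed, at a non-contact point each $d_e(\varphi)$ is a minimum of root counts of the same finitely many cubics.

Suppose $w_\varphi(\Lambda)\leq3$, and take $u$ from Lemma \ref{test}. Let $z$ minimize $g=\nu(u)-\varphi$ on $\Lambda$. Since $\varphi(z)\leq\psi_u(z)$, there is an $i$ with $g_u\geq-g(z)$ on $[z,x_i)$. Thus $g\leq g(z)$ at every contact point of this ray. Let $e$ be the exit through which the ray leaves $\Lambda$. If $e$ does not run along $\Sigma$, the points just beyond $e$ are contact points with $g>g(z)$. If $e$ runs along $\Sigma$, then $z_i$ is such a point. Both cases are contradictory, so $\varphi$ is tight.\qed

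\subsection{Proof of Theorem \ref{model}}
Separatedness and properness can be tested on discrete valuation rings whose generic point maps to a given dense open substack, with field extensions allowed \cite[Tags 0E95, 0CQM]{St}. So $\CX_n$ is proper, by Propositions \ref{local} and \ref{val}. Its stabilizers are then finite and diagonalizable, and it is tame. Its coarse space is covered by the schemes $\Spec A^D$ of Proposition \ref{local}, hence is a proper scheme.

We now use \cite[Thm.~1.2]{Be}. It states that a smooth tame stack of finite presentation over a quasi-compact base, with diagonalizable stabilizers, admits a sequence of smooth blow-ups and root stacks after which the coarse space is smooth over the base. The sequence is functorial for smooth stabilizer-preserving morphisms, so it is trivial over the locus without stabilizers. Let $X_n$ be the resulting coarse space. A root stack does not change the coarse space, and a blow-up induces a projective morphism on it. Hence $X_n$ is a smooth proper scheme over $\BZ$. Its generic fiber is birational to $M_{2,n}$, so all its fibers are geometrically connected.\qed

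\part{Torsion classes}

\section{Torsion on the Siegel threefold}\label{s:Siegel}

Fix a prime $p$. Let $G=\Sp_4$, with standard representation $V$, and let $\Gamma=G(\BZ)$ and $\Gamma_1=\pm\Gamma(p)$. We identify $H^*(\Gamma,-)$ with the cohomology of the orbifold $\CA_2$, and write $H^*_c$ for cohomology with compact supports.

The finite group $\Gamma/\Gamma_1$ acts faithfully on the flag variety of $G$ in characteristic $p$. Fix an $\BF_q$-point $\eta$ of this variety with trivial stabilizer, and let $O=W(\BF_q)$. All representations are taken over $O$.

\begin{theorem}\label{Siegel}
For every $j$ there are an integer $m\geq1$ and a torsion class $t\in H^3_c(\Gamma,V^{\otimes m})$ whose image in $H^3(\Gamma,V^{\otimes m})$ has order at least $p^j$.
\end{theorem}

\subsection{Representations}
For a dominant weight $\lambda=(a,b)$, with $a\geq b\geq0$, let $\nabla(\lambda)$ be the module of sections of the corresponding line bundle on the flag variety. It is free over $O$. The sum $\bigoplus\nabla(\lambda)$ is a ring, and remains a domain modulo $p$. We use the following facts from \cite[II.2.3, II.3.15--3.18, II.14.20]{Ja}.
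\begin{itemize}
\item The multiplication $\nabla(\lambda)\otimes\nabla(\mu)\to\nabla(\lambda+\mu)$ is surjective.
\item Over $\bar\BF_p$, the module $\nabla(\lambda)$ has simple socle $L(\lambda)$. If $\lambda$ is $p^s$-restricted, then $L(\lambda)$ is simple for the Frobenius kernel $G_s$. Moreover $L(\lambda+p^s\mu)=L(\lambda)\otimes L(\mu)^{[s]}$.
\item For $\sigma_l=(p^l-1)\cdot(2,1)$, the Steinberg module $\nabla(\sigma_l)$ has rank $p^{4l}$ and is simple modulo $p$. In particular it is self-dual over $O$.
\end{itemize}
A map of finite free $O$-modules is called \emph{pure} if it is injective modulo $p$.

\begin{lemma}\label{pure}
For $\lambda\neq0$, there is a pure $G$-map $\nabla(\lambda)\to V^{\otimes m}$ for some $m\geq1$.
\end{lemma}

\begin{proof}
Choose $l$ such that $\sigma_l-\lambda$ is dominant. Since $\bigoplus\nabla(\mu)$ is a domain modulo $p$, multiplication gives a pure map
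\[
\nabla(\lambda)\longrightarrow\nabla(\sigma_l)\otimes\nabla(\sigma_l-\lambda)^\vee\simeq\nabla(\sigma_l)^\vee\otimes\nabla(\sigma_l-\lambda)^\vee .
\]
We have $\nabla(1,0)=V$, and $\nabla(1,1)$ is a quotient of $V\otimes V$. So every $\nabla(\mu)$ is a quotient of a tensor power of $V$. Now dualize, and use $V\simeq V^\vee$.
\end{proof}

\begin{lemma}\label{factor}
Let $\lambda=(a,a)+p^k\sigma_l$, with $a<p^k$ and $l>3k$. Then $L(\lambda)$ is not a composition factor of any $\nabla(c,c)\otimes\bar\BF_p$.
\end{lemma}

\begin{proof}
Put $s=k+l$. The module $L(\lambda)$ is simple for $G_s$, and has dimension at least $p^{4l}>p^{3s}$. On the other hand, $\nabla(c,c)$ consists of the sections of a line bundle on the Lagrangian Grassmannian, which has dimension $3$. Let $F$ be the field of $p^s$-th powers of rational functions on this variety. The rational sections of the line bundle form an $F$-vector space of dimension $p^{3s}$, on which $G_s$ acts $F$-linearly. Simple $G_s$-modules over $\bar\BF_p$ are absolutely simple. So every simple $G_s$-subquotient of this space has dimension at most $p^{3s}$.
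\end{proof}

\subsection{Classes in degree two}
We need one vanishing and one non-vanishing statement. By \cite[Thm.~2.1(2)]{Pe} and Poincar\'e duality,
\begin{equation}\label{van}
H^2(\Gamma,\nabla(a,b))\otimes\BQ=0\qquad\text{for }a\neq b .
\end{equation}

\begin{proposition}\label{SK}
There are an integer $a>0$ and a class $x\in H^2_c(\Gamma_1,\nabla(a,a))$ whose image in $H^2(\Gamma_1,\nabla(a,a))$ has infinite order.
\end{proposition}

\begin{proof}
Newforms of level $\Gamma_0(p)$ and large even weight exist with either Atkin--Lehner sign \cite{Mar}. So, for some even $a>0$, there is a newform of level $p$ and weight $2a+4$ whose representation $\pi$ has the untwisted Steinberg representation at $p$. The weight is divisible by $4$, so $\varepsilon(\frac12,\pi)=-1$.

We apply \cite[Thm.~3.1]{Sc}. It states that if $S$ is a non-empty set of places at which $\pi$ is square-integrable, and $\varepsilon(\frac12,\pi)=(-1)^{\#S}$, then the Saito--Kurokawa lift $\Pi$ attached to $(\pi,S)$ is a cuspidal representation of $\mathrm{PGSp}_4$. Take $S=\{p\}$. Then $\Pi$ is unramified at the finite places other than $p$. Its component at $p$ is the constituent $\tau(T,\nu^{-1/2})$ of an unramified principal series, so it has Iwahori-fixed vectors. As $\infty\notin S$, its archimedean component is the non-tempered member of the packet. This representation has $(\mathfrak g,K)$-cohomology in degrees $2$ and $4$ with coefficients of weight $(a,a)$, cf.\ \cite[\S4]{Pe}.

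Cuspidal cohomology injects into the image of $H^*_c\to H^*$ \cite[Cor.~5.5]{Bo}. Restricting from Iwahori level to $\Gamma_1$ gives the result.
\end{proof}

From now on, fix $a$ and $x$, and put $N=\nabla(a,a)$.

\begin{lemma}\label{CSP}
There is a constant $c$ with the following property. If $p^ix$ vanishes in $H^2(\Gamma',N/p^k)$ for some subgroup $\Gamma'\subset\Gamma_1$ of finite index, then $i\geq k-c$.
\end{lemma}

\begin{proof}
Every class in degree one with finite coefficients dies on a subgroup of finite index. By the Hochschild--Serre spectral sequence, the class of $p^ix$ in $H^2(\Gamma_1,N/p^k)$ is therefore inflated from the profinite completion $\widehat\Gamma_1$.

By the congruence subgroup property \cite{BMS}, we have $\widehat\Gamma=G(\widehat\BZ)$. So $\widehat\Gamma_1$ contains the uniform group $K_p=\ker(G(\BZ_p)\to G(\BZ/p^2))$ as a closed normal subgroup. The groups $H^*(K_p,N)$ are finitely generated over $\BZ_p$. They are torsion, by Lazard's comparison with Lie algebra cohomology \cite[V.2.4.10]{La} and Whitehead's lemma, since $N\otimes\BQ$ is irreducible and non-trivial. Thus $H^s(K_p,N/p^k)$ has exponent bounded independently of $k$ for $s\leq2$. By Hochschild--Serre again, so has $H^2(\widehat\Gamma_1,N/p^k)$.

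It follows that $p^{i+c_1}x$ is divisible by $p^k$ in $H^2(\Gamma_1,N)$, for a constant $c_1$. This module is finitely generated, and $x$ has infinite order in it. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{Siegel}}
Choose $k\geq j+c$ such that $p^k$ exceeds $a$, and also exceeds the order of vanishing of every non-zero element of $N/p$ at every point of the orbit of $\eta$. Choose $l>3k$ so large that some $F\in\nabla(\sigma_l)$ is non-zero modulo $p$ at $\eta$ and vanishes at the other points of the orbit. This is possible because $\sigma_1$ is ample. Put $\lambda=(a,a)+p^k\sigma_l$.

\emph{The class $t$.} For $\gamma\in\Gamma(p)$ we have $\gamma F\equiv F$ modulo $p$. Hence $F^{p^k}$ is invariant modulo $p^k$ under $\Gamma(p)$. It is also fixed by $-1$, because $p^k(p^l-1)$ is even. So we can define
\[
y=\mathrm{cores}_{\Gamma_1}^{\Gamma}\big(F^{p^k}\cdot x\big)\in H^2_c(\Gamma,\nabla(\lambda)/p^k).
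\]
Embed $\nabla(\lambda)$ purely in $M=V^{\otimes m}$, by Lemma \ref{pure}. Let $t\in H^3_c(\Gamma,M)$ be the Bockstein of the image of $y$. It is killed by $p^k$.

\emph{A pure map.} Let $M_0\subset M$ be the intersection of $M$ with the sum of the isotypic components of $M\otimes\BQ$ of highest weights $(b,b)$, $b\geq0$. The quotient $Q=M/M_0$ is free, and $H^2(\Gamma,Q)$ is torsion by \eqref{van}.

The character of $M_0$ is a sum of characters of modules $\nabla(b,b)$. By Lemma \ref{factor}, the socle $L(\lambda)$ of $\nabla(\lambda)\otimes\bar\BF_p$ does not occur in $M_0\otimes\bar\BF_p$. So these two submodules of $M\otimes\bar\BF_p$ intersect trivially, and $\nabla(\lambda)\to Q$ is pure.

Let $g$ run through representatives of $\Gamma/\Gamma_1$, including $1$. The map
\begin{equation}\label{Phi}
\bigoplus\nolimits_gN\longrightarrow\nabla(\lambda)\longrightarrow Q,\qquad(n_g)\longmapsto\sum\nolimits_g(gF)^{p^k}n_g,
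\end{equation}
is pure as well. Indeed, if the sum is zero modulo $p$, then $n_g$ vanishes to order at least $p^k$ at $g\eta$. By the choice of $k$, it is zero modulo $p$.

\emph{The order of $t$.} Suppose that $p^it$ maps to zero in $H^3(\Gamma,M)$. Then the image of $p^iy$ in $H^2(\Gamma,Q/p^k)$ lifts to a class in $H^2(\Gamma,Q)$. This lift is torsion, so it is the Bockstein of a class in degree one with finite coefficients. It therefore dies on a subgroup $\Gamma'\subset\Gamma(p^k)$ of finite index.

The restriction of $y$ to $\Gamma'$ is $\sum_g(gF)^{p^k}\cdot g_*x$. Modulo $p^k$, the map \eqref{Phi} is a split injection of trivial $\Gamma'$-modules. Taking the component $g=1$, we see that $p^ix$ vanishes in $H^2(\Gamma',N/p^k)$. By Lemma \ref{CSP}, we get $i\geq k-c\geq j$.\qed

\section{From the Siegel threefold to $X_n$}\label{s:transfer}

\subsection{Classes attached to sections}
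Fix $m$ and a torsion class $t\in H^3_c(\Gamma,V^{\otimes m})$. Let $E\to S$ be a principally polarized abelian scheme of relative dimension two over a smooth variety. The local system $H_1(E/S,O)$ is the pull-back of $V$, and $t$ pulls back to a class $t_S\in H^3(S,V^{\otimes m})$. By the exponential sequence, a section $s$ of $E$ has a class $[s]\in H^1(S,V)$. Given $m$ sections, we contract with the symplectic pairing to get
\[
\tau_S=\big\langle t_S,\ [s_1]\cup\dots\cup[s_m]\big\rangle\in H^{m+3}(S,O).
\]
This class is compatible with pull-back.

Let $n=r+m$, with $r\geq4$. Let $U$ be the open locus in $\CX_n\otimes\BC$ of objects without automorphisms for which $C$ is a nodal curve of compact type. By Theorem \ref{model}, it is a dense open subset of $X=X_n\otimes\BC$. The Jacobian of $C$ is an abelian scheme over $U$. The generic sections $s_i=P_{r+i}-P_1$ extend over $U$, because $U$ is smooth. This defines $\tau_U$. Put $\delta=\#\Sp_4(\BF_3)$.

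\begin{proposition}\label{extend}
The class $\delta\tau_U$ is the restriction of a torsion class in $H^{m+3}(X,O)$.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the $m$-th fiber power of the universal abelian surface over the moduli space $\CA_2[3]$ of level three. It is proper over $\CA_2$, so $\tau_{\mathcal K}$ lifts to a torsion class with compact support.

Let $U'\to U$ be the \'etale cover of degree $\delta$ given by level three structures. Choose a smooth compactification $Y$ of $U'$ with a morphism $g\colon Y\to X$ and a morphism to a compactification of $\mathcal K$, extending the given maps. The preimage of $\mathcal K$ in $Y$ is open, contains $U'$, and is proper over $\mathcal K$. Pulling back and extending by zero gives a torsion class $\tau_Y$ that restricts to $g^*\tau_U$ on $U'$. Since $g^{-1}(U)=U'$, the Gysin image $g_*\tau_Y$ restricts to $\delta\tau_U$ on $U$.
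\end{proof}

\subsection{A test variety}
To bound the order of $\tau_U$ from below, we use $r$ auxiliary marks to stay inside $U$. The argument for their existence is a variant of \cite[Lem.~5.2]{dJ}.

\begin{lemma}\label{B}
There are a smooth connected variety $B$, a stable curve $C_B\to B$ of genus two and compact type, and sections $q_1,\dots,q_r$ of it, such that:
\begin{itemize}
\item[(i)] the Jacobian has a level three structure, and $B\to\CA_2[3]$ is proper, surjective and generically finite;
\item[(ii)] on each component of each fiber, the $q_i$ give at least seven distinct smooth points.
\end{itemize}
\end{lemma}

\begin{proof}
The moduli space $\CM$ of such curves with level three structure satisfies (i). Sections as in (ii) exist on finitely many connected \'etale charts $\CM_\alpha$ covering $\CM$. Normalize $\CM$ in a finite Galois extension of its function field containing the function fields of all $\CM_\alpha$. Let $B$ be a resolution of this normalization on which all conjugates of the given rational sections are regular. At each point of $B$, some conjugate of some rational map $B\dashrightarrow\CM_\alpha$ is regular. Hence these conjugates satisfy (ii).
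\end{proof}

We fix $B$ once and for all. It does not depend on $m$ or $t$, and we can enlarge $r$ by repeating sections. Let $\delta'$ be the degree of $B$ over $\CA_2$. By transfer, the kernel of $H^3(\Gamma,V^{\otimes m})\to H^3(B,V^{\otimes m})$ is killed by $\delta'$.

The sections $q_1,\dots,q_r$ and the $m$ tautological sections define a rational map from the fiber power $C_B^m$ to $X$. Let $W\to C_B^m$ be a proper birational morphism, with $W$ smooth, on which this map is regular.

\begin{lemma}\label{inU}
The morphism $W\to X$ factors through $U$.
\end{lemma}

\begin{proof}
Given a closed point of $W$, choose an arc $\Spec\BC[[T]]\to W$ through it, with generic point in a prescribed dense open subset. As $X$ is separated, it suffices to extend the generic $n$-pointed curve over the arc to a point of $U$. Start from the pull-back of $C_B$.

Suppose its special fiber is smooth. Seven distinct points of the curve give at least four distinct marks, so (c) holds. Seven points also exclude automorphisms.

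Otherwise, the special fiber consists of two elliptic curves. Insert at the node a chain of rational curves such that all sections become smooth and each inserted curve meets a section. The hyperelliptic involution extends, and acts by $-1$ on both branches at each node. Take the stack quotient at the nodes and the coarse quotient elsewhere. This exhibits the curve as a double cover of a twisted chain, \'etale at the nodes. Here $L$ has degree $\frac32$ on the two ends and degree $0$ on the other components. So (a) and (b) hold. Each end carries at least four distinct marks, which gives (c). There are no automorphisms, since each elliptic component carries seven distinct marked points and each rational component carries three special points.
\end{proof}

\begin{lemma}\label{detect}
If an integer $e$ kills $\tau_U$, then $e\delta'$ kills the image of $t$ in $H^3(\Gamma,V^{\otimes m})$.
\end{lemma}

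\begin{proof}
Let $\pi\colon W\to B$ be the projection. It is proper, of relative dimension $m$. The abelian schemes pulled back from $U$ and from $B$ agree generically on the smooth variety $W$, hence everywhere. So $\tau_U$ pulls back to $\tau_W=\langle\pi^*t_B,\theta\rangle$, where $\theta=[s_1]\cup\dots\cup[s_m]\in H^m(W,V^{\otimes m})$.

The class $\pi_*(\theta\cup\theta)\in H^0(B,V^{\otimes m}\otimes V^{\otimes m})$ can be computed on a general fiber of $\pi$. This fiber is birational to $C^m$ for a smooth curve $C$. On it, $[s_i]$ is the pull-back from the $i$-th factor of the identity element of $H^1(C)\otimes H_1(C)$. Thus $\pi_*(\theta\cup\theta)$ is, up to sign, the tensor inverse to the unimodular pairing on $V^{\otimes m}$. The projection formula gives
\[
\pi_*(\tau_W\cup\theta)=\pm\,t_B .
\]
So $e$ kills $t_B$, and the lemma follows from the definition of $\delta'$.
\end{proof}

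\subsection{Proof of Theorems \ref{tors} and \ref{main}}
By Theorem \ref{Siegel}, choose $m$ and $t$ such that the image of $t$ in $H^3(\Gamma,V^{\otimes m})$ has order at least $p^j\delta\delta'$. Let $n=r+m$, with $r$ as large as we wish. By Proposition \ref{extend} and Lemma \ref{detect}, the module
\[
H^{m+3}(X_n(\BC),O)=H^{m+3}(X_n(\BC),\BZ)\otimes O
\]
contains a torsion element of order at least $p^j$. As $O$ is unramified over $\BZ_p$, the integral cohomology group contains an element of order $p^j$. This proves Theorem \ref{tors}.

Finally, write $A$ as a direct sum of cyclic groups of prime power order. For each summand, choose $n\geq15$ as in Theorem \ref{tors}, and let $X$ be the product over $\BZ$ of the corresponding schemes $X_n$. (If $A=0$, take $X=X_{15}$.) The pull-backs of the cohomology groups of the factors in positive degree form a direct sum in $H^*(X(\BC),\BZ)$. This sum contains $A$. The generic fiber of $X$ is a product of varieties of general type, by \cite{Schw,BM}. This proves Theorem \ref{main}.\qed

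\end{document}
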